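\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbb E}
\newcommand{\un}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\vx}{\mathbf x}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\os}[1]{(#1)^{\wedge}}

\begin{document}

\title{Construction of a Haag--Kastler net from a reflection positive Euclidean measure}
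\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a Euclidean invariant, reflection positive random scalar field on $\R^d$, $d\ge2$, with a finite moment of some order $q>4$. We prove that its real-time field has closed extensions affiliated with a Haag--Kastler net, which acts on an enlargement of the Osterwalder--Schrader Hilbert space. No energy bound, growth condition, time-zero field or clustering property is assumed. It follows that a scalar Wightman theory is associated with a local net whenever its Schwinger functions are the moments of such a measure.
\end{abstract}

\tableofcontents

\section{Introduction}

Our subject is the passage from a Euclidean random field to a net of von Neumann algebras on Minkowski space. The datum is a probability measure $\mu$ on $\cD'(\R^d,\R^m)$, with $d\ge2$. We write $\phi$ for any one of the $m$ components of the canonical variable. A random variable is \emph{localised} in a set if it is measurable with respect to the fields smeared inside that set. Let $\theta$ be the reflection of the time coordinate $\xi_0$, and let $L^2_+$ be the space of square integrable variables localised in $\{\xi_0>0\}$. Our assumptions are:
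\begin{itemize}
\item[(E1)] $\mu$ is invariant under $\R^d\rtimes O(d)$, each component being a scalar.
\item[(E2)] $\E[\overline{\theta F}F]\ge0$ for all $F\in L^2_+$.
\item[(E3)] For some $q>4$, $\E|\phi(u)|^q<\infty$ for all $u\in C_c^\infty(\R^d)$.
\end{itemize}
The form in (E2) defines the Osterwalder--Schrader space $\cH$, a contraction $F\mapsto\hat F$ from $L^2_+$ to $\cH$ with dense range, and the vacuum $\Omega=\hat1$. By \cite{FOS83,KL83}, $\cH$ carries a representation $U$ of the Poincar\'e group, with Hamiltonian $H\ge0$. One would like to reconstruct the local observables as well.

By a \emph{Haag--Kastler net} \cite{HK64} we mean an increasing map $\cO\mapsto\fA(\cO)$ from open double cones to von Neumann algebras, such that spacelike separated algebras commute. It must be covariant under a strongly continuous unitary representation of the proper orthochronous Poincar\'e group, with spectrum in the closed forward cone and an invariant unit vector.

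Whether quantum fields give rise to such a net is an old problem, see \cite{BZ64} and the review \cite{BY92}. The fields are unbounded, and commutation on a dense domain does not imply commutation of spectral projections \cite{Nel59}. There are criteria for the existence of a net \cite{DSW86,BY90,Buc90}, but they are difficult to check from Euclidean data.

To our knowledge, two general methods start from the Euclidean side. Driessler and Fr\"ohlich \cite{DF77}, see also \cite[Ch.~19]{GJ87}, impose regularity conditions under which the field is bounded by the first power of $H$, and then apply a commutator theorem. Schlingemann \cite{Sch99}, following a proposal of Seiler \cite{Sei82}, builds the net from observables localised at a sharp time, whose existence he has to assume. Neither hypothesis follows from (E1)--(E3). For instance, a generalised free field of large dimension has no restriction to a sharp time, and a constant field with an unbounded law satisfies no energy bound of any order.

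In chiral conformal field theory, fields of higher dimension were treated in \cite{CTW22}. Very recently, a criterion for the existence of the net of a unitary vertex operator algebra was given in \cite{HT26}, and the general case was treated in \cite{WY26}. These works make essential use of conformal symmetry on the circle.

We show that (E1)--(E3) suffice. Fix $q'\in(4,q)$, define $p$ by $1/p+2/q'=1/2$, and set
\[
\cD_T:=\{\hat G:\ G\in L^p(\mu)\text{ localised in }\{\xi_0>T\}\}.
\]
This is a dense subspace of $\cH$. For a double cone $\cO$, let $T(\cO)$ be the least integer not smaller than $3+\sup_{x\in\cO}|x_0|$. For $\hat G\in\cD_{T(\cO)}$, the $\cH$-valued distribution $\os{\phi(\xi)G}$ continues analytically to real times (Proposition \ref{p:field}). Its boundary value defines the \emph{real-time field} $\Phi(f)\hat G$ for $f\in C_c^\infty(\cO)$.

When all moments are finite, we let $\cH_0$ be the closed span of $\Omega$ and of the vectors $\os{\phi_1(u_1)\cdots\phi_n(u_n)}$. Here the $\phi_j$ are components and the $u_j$ are supported in successive disjoint slabs of positive times. This is the Hilbert space of the Schwinger functions.

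\begin{theorem}\label{t:net}
Assume (E1)--(E3). There exist a separable Hilbert space $\cK\supset\cH$, an extension of $U$ to $\cK$, and a Haag--Kastler net $\fA$ on $\cK$ with the following property. For every component, every double cone $\cO$ and every real $f\in C_c^\infty(\cO)$, the operator $\Phi(f)$ on $\cD_{T(\cO)}$ has a closed symmetric extension affiliated with $\fA(\cO)$.

If all moments are finite, the vacuum sector $\cK_0:=\overline{\bigcup_\cO\fA(\cO)\Omega}$ contains $\cH_0$.
\end{theorem}

The construction has three stages:
\begin{center}\small
\begin{tabular}{ccccccc}
Measure&$\overset{(1)}{\longrightarrow}$&Almost local operators&$\overset{(2)}{\longrightarrow}$&Resolvents&$\overset{(3)}{\longrightarrow}$&Net
\end{tabular}
\end{center}

In stage (1) we mollify $\phi$ at scale $\eps$ and truncate it at a height $\eps^{-M}$. This is where the measure is needed: the truncated variable is again a reflection positive observable. It is bounded, so it defines a bounded operator on states of energy at most $1/\eps$. We show that at spacelike separation these operators commute on low energy states, up to errors smaller than any power of $\eps$.

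Their norms diverge, so in stage (2) we pass to bounded functions of them. An arbitrary function could move a state to energies where locality is lost. We use the resolvent of an \emph{averaged square} $\int w(x)A(x)^2dx$. The time derivatives of this operator are almost dominated by the operator itself, and as a result its resolvent transfers little energy.

Stage (3) is the limit $\eps\to0$, in which locality becomes exact. The moment assumption serves only to recover $\Phi(f)$ from the limiting operators.

Our second result concerns Wightman fields \cite{SW64}. Uniqueness of the vacuum is not required.

\begin{theorem}\label{t:W}
Consider finitely many hermitian scalar Wightman fields in dimension $d\ge2$. Assume that their Schwinger functions agree, at non-coincident points, with the moments of a measure that satisfies (E1), (E2) and has moments of all orders. Then there is a Haag--Kastler net with cyclic vacuum, on a separable Hilbert space containing the Wightman space, with the same vacuum and an extension of the same Poincar\'e representation, such that each field smeared with a real $f\in C_c^\infty(\cO)$ has a closed symmetric extension affiliated with $\fA(\cO)$.
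\end{theorem}

We allow the Hilbert space to be enlarged, as in the general formulation of the problem in \cite{BY92}. We do not know whether one can always take $\cK=\cH$, and we make no claim about uniqueness of the vacuum in $\cK$. We treat neither fields with spin nor Wightman theories that do not come from a measure.

\subsubsection*{Notations}
Euclidean points are denoted by $\xi$ and Minkowski points by $x=(x_0,\vx)$. The translate of a variable $G$ by $\xi$ is $G_\xi$, and $\tau_t$ is translation by $t$ in Euclidean time. Scalar products are linear in the second argument. We write $\cH_b$ for the space of vectors of bounded energy, and $\alpha_\gamma=U(\gamma)\cdot U(\gamma)^*$.

The parameter $\eps$ runs over $\{1/2,1/3,\dots\}$, and $O(\eps^\infty)$ means $O(\eps^n)$ for every $n$. We set
\[
\Pi_a:=\un(H\le\eps^{-a}),\qquad \Pi:=\Pi_1 .
\]
Constants $c,C>0$ never depend on $\eps$.

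\section{Euclidean observables as quadratic forms}

Let $\Lambda_s$ be the boost of rapidity $s$ in the $(x_0,x_1)$ plane. Its continuation to $s=i\vt$, with $x_0=i\xi_0$, is the rotation
\[
R_\vt(\xi_0,\xi_1)=(\xi_0\cos\vt+\xi_1\sin\vt,\ -\xi_0\sin\vt+\xi_1\cos\vt).
\]
Let $\cD_c$ be the space of vectors $\hat F$ with $F$ localised in a compact subset of $\{\xi_0>0\}$. We use the following published result.

\begin{theorem}[\cite{KL83}, see also \cite{FOS83}]\label{t:KL}
Under (E1) and (E2) there is a strongly continuous unitary representation $U$ of the proper orthochronous Poincar\'e group on $\cH$, fixing $\Omega$, such that:
\begin{enumerate}
\item The translations $U(x)=e^{i(x_0H-\vx\cdot\mathbf P)}$ have spectrum in the closed forward cone, and $e^{-tH}\hat F=\os{\tau_tF}$ for $t\ge0$.
\item $U(\gamma)\hat F=\os{\gamma F}$ for spatial motions $\gamma$.
\item $U(\Lambda_s)=e^{isK}$, where $e^{-\vt K}\hat F=\os{R_\vt F}$ for $\hat F\in\cD_c$ and $|\vt|$ small enough, depending on $F$.
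\end{enumerate}
\end{theorem}

The formula in item 2 also defines unitaries for spatial reflections. The maps in item 3 form a symmetric local semigroup. By the theorem of Klein and Landau \cite{KL81}, such a semigroup has a unique self-adjoint generator, and this generator is essentially self-adjoint on a space of vectors obtained by applying the semigroup. Hence $\cD_c$ is a core for $K$.

Differentiating $U(\Lambda_s)e^{-tH}=e^{-t(H\cosh s-P_1\sinh s)}U(\Lambda_s)$ gives
\begin{equation}\label{e:KH}
Ke^{-tH}=e^{-tH}K-itP_1e^{-tH}\quad\text{on }D(K),\qquad t>0.
\end{equation}
For complex $z$ we define $U(z)$ by the functional calculus.

The next lemma is the classical multiple reflection bound \cite{GJ87}.

\begin{lemma}\label{l:form}
Let $G$ be bounded and localised in $\{|\xi_0|<\delta\}$. There is a unique form $[G]$ on $D(e^{\delta H})$ such that
\begin{equation}\label{e:form}
|\langle\psi,[G]\chi\rangle|\le\|G\|_\infty\|e^{\delta H}\psi\|\,\|e^{\delta H}\chi\|
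\end{equation}
and $\langle\hat F_1,[G]\hat F_2\rangle=\E[\overline{\theta F_1}\,G\,F_2]$ for all $F_1,F_2\in L^2$ localised in $\{\xi_0>\delta\}$.
\end{lemma}

\begin{proof}
Write $(F_1,F_2)=\E[\overline{\theta F_1}F_2]$ and $S_GF=\tau_\delta G\cdot\tau_{2\delta}F$. The map $S_G$ has norm at most $\|G\|_\infty$ on $L^2_+$, and
\[
(F_1,S_GF_2)=\E[\overline{\theta\tau_\delta F_1}\,G\,\tau_\delta F_2]=(S_{\overline{\theta G}}F_1,F_2).
\]
Thus $S=S_{\overline{\theta G}}S_G$ is symmetric for $(\cdot,\cdot)$. Iterating the Schwarz inequality,
\[
(F,SF)\le(F,F)^{1-2^{-n}}(F,S^{2^n}F)^{2^{-n}}.
\]
The upper limit of the right side is at most $\|G\|_\infty^2(F,F)$. So $S_G$ induces an operator $\hat S_G$ on $\cH$ of norm at most $\|G\|_\infty$. We take $[G]=e^{\delta H}\hat S_Ge^{\delta H}$.
\end{proof}

On $\cH_b$ the form $[G]$ does not depend on $\delta$. It is linear in $G$, its adjoint is $[\overline{\theta G}]$, and it is covariant under spatial motions and reflections. The form $G(z):=U(z)[G]U(-z)$ on $\cH_b$ is entire in $z$. For $z=(i\xi_0,\xi_1,\dots,\xi_{d-1})$, the definition of $\hat S_G$ gives
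\begin{equation}\label{e:rules}
[G_\xi]=G(z),\qquad [F\,G_\xi]=[F]\,U(z)\,[G]\,U(-z).
\end{equation}
In the second formula, $F$ and $G$ are localised in $\{|\xi_0|<\delta\}$ and $\xi_0\ge2\delta$. The product makes sense because $e^{2\delta H}U(z)$ is then bounded.

\begin{lemma}\label{l:CR}
Let $G$ be bounded and localised in a ball $B(0,\rho)$. For $\psi,\chi\in\cH_b$, the function
\[
s+i\vt\longmapsto\langle U(\Lambda_s)^*\psi,\,[R_\vt G]\,U(\Lambda_s)^*\chi\rangle
\]
is entire.
\end{lemma}

\begin{proof}
The form $b_\vt(\psi,\chi)=\langle\psi,[R_\vt G]\chi\rangle$ is continuous in $\vt$ and satisfies \eqref{e:form} with $\delta=\rho$. We claim that
\begin{equation}\label{e:der}
\partial_\vt b_\vt(\psi,\chi)=b_\vt(\psi,K\chi)-b_\vt(K\psi,\chi),\qquad \psi,\chi\in e^{-2\rho H}D(K).
\end{equation}
First let $\psi,\chi\in e^{-2\rho H}\cD_c$. Rotation invariance and $R_{-\eta}\theta=\theta R_\eta$ give
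\[
b_{\vt+\eta}(\psi,\chi)=b_\vt(e^{-\eta K}\psi,e^{\eta K}\chi)
\]
for small $\eta$. If $\chi=e^{-2\rho H}\hat F$, then commuting the rotation with the translation gives
\[
e^{\rho H}e^{\eta K}\chi=e^{-\rho(2\cos\eta-1)H-2i\rho\sin\eta\,P_1}\,e^{\eta K}\hat F .
\]
This is differentiable in norm at $\eta=0$, which proves \eqref{e:der} for these vectors. By \eqref{e:KH},
\[
\|e^{\rho H}Ke^{-2\rho H}\chi_0\|\le C(\|\chi_0\|+\|K\chi_0\|).
\]
Since $\cD_c$ is a core for $K$, the integrated form of \eqref{e:der} extends to $e^{-2\rho H}D(K)$.

The space $\cH_b\cap D(K)$ is invariant under $U(\Lambda_s)$. It is contained in $e^{-2\rho H}D(K)$, because
\[
U(\Lambda_s)e^{2\rho H}\chi=e^{2\rho(H\cosh s-P_1\sinh s)}U(\Lambda_s)\chi
\]
is differentiable in $s$ for $\chi$ in this space. For such vectors, \eqref{e:der} is the Cauchy--Riemann equation $\partial_\vt=i\partial_s$. A general vector of $\cH_b$ is the limit of its smooth averages over small boosts. These belong to $D(K)$ and have uniformly bounded energy, so the corresponding functions converge locally uniformly.
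\end{proof}

In particular, if $G$ is invariant under $O(d)$, then $[G]$ is Lorentz invariant on $\cH_b$.

\section{Locality at small scales}

Only (E1) and (E2) are used in this section.

\subsection{Families of operators}

\begin{definition}
Let $\fM$ be the set of families $X=(X_\eps)$ of bounded operators on $\cH$ such that $\|X\|=O(\eps^{-N})$ for some $N$, and
\[
\|(1-\Pi_b)X\Pi_a\|+\|(1-\Pi_b)X^*\Pi_a\|=O(\eps^\infty),\qquad 0<a<b<1.
\]
Let $\fN$ be the set of $X\in\fM$ such that $\|\Pi_aX\Pi_a\|=O(\eps^\infty)$ for all $0<a<1$.
\end{definition}

Inserting an intermediate projection shows that $\fM$ is a unital $*$-algebra, that $\|X\Pi_a\|=O(\eps^\infty)$ for $X\in\fN$, and that $\fN$ is a two-sided $*$-ideal.

Let $\gamma_\eps$ stay in a compact subset of the Poincar\'e group. For $a<a'$ and small $\eps$, the spectrum condition gives $(1-\Pi_{a'})U(\gamma_\eps)^{\pm1}\Pi_a=0$. Therefore $(X_\eps)\mapsto(\alpha_{\gamma_\eps}X_\eps)$ is an automorphism of $\fM$ that preserves $\fN$.

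We write $\partial X=i[H,X]$ for the derivative along time translations.

\begin{lemma}\label{l:crit}
If $\|\partial^kX\|\le C_k\eps^{-N}$ for all $k\ge0$, with $N$ independent of $k$, then $X\in\fM$.
\end{lemma}

\begin{proof}
Let $\kappa=\eps^{-b}-\eps^{-a}$. Choose $h\in L^1(\R)$ such that $\int h(t)e^{it\omega}dt=(i\omega)^{-k}$ for $\omega\ge1$. Then
\[
(1-\Pi_b)X\Pi_a=\kappa^{-k}\int h(t)\,(1-\Pi_b)\,e^{itH/\kappa}(\partial^kX)e^{-itH/\kappa}\,\Pi_a\,dt=O(\eps^{bk-N}).
\]
The same bound holds for $X^*$.
\end{proof}

\begin{definition}
A \emph{scalar family} is a family $F=(F_\eps)$ of real, $O(d)$-invariant random variables, with $F_\eps$ localised in $B(0,\eps)$ and $\|F_\eps\|_\infty=O(\eps^{-N})$ for some $N$. For $f\in C_c^\infty(\R^d)$ we set
\[
A_F(f):=\int f(x)\,\Pi F(x)\Pi\,dx .
\]
\end{definition}

We allow $f$ to depend on $\eps$, provided that it stays in a bounded subset of $C_c^\infty$. By \eqref{e:form},
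\[
\|A_F(f)\|\le e^2\|F\|_\infty\|f\|_{L^1}.
\]
Moreover $A_F(f)^*=A_F(\bar f)$ and $\partial A_F(f)=-A_F(\partial_0f)$, so $A_F(f)\in\fM$ by Lemma \ref{l:crit}. Since $[F]$ is Lorentz invariant,
\begin{equation}\label{e:cov}
\alpha_{\gamma_\eps}A_F(f)-A_F(f\circ\gamma_\eps^{-1})\in\fN
\end{equation}
whenever $\gamma_\eps$ stays in a compact set.

\subsection{Spacelike commutators}

As in \cite{Sei82,Sch99}, we derive locality from Euclidean commutativity by means of complex boosts. Here the observables are not sharply localised, and the result is only asymptotic.

\begin{proposition}\label{p:loc}
Let $F,G$ be scalar families, and let $f,g$ be supported in fixed, spacelike separated compact sets. Then $[A_F(f),A_G(g)]\in\fN$.
\end{proposition}

\begin{proof}
Fix $b\in(0,1)$ and consider the entire operator-valued functions
\[
C_+(z)=\Pi_b[F]\,\Pi\,G(z)\Pi_b,\qquad C_-(z)=\Pi_bG(z)\,\Pi\,[F]\Pi_b .
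\]
Translations commute with the projections, so
\[
\Pi_b[A_F(f),A_G(g)]\Pi_b=\iint f(x)g(x+z)\,\alpha_x\big(C_+(z)-C_-(z)\big)\,dz\,dx .
\]
In this integral $z$ stays in a compact set of spacelike vectors. Up to an element of $O(d-1)$, which acts on $C_\pm$ by unitary conjugation, it has the form
\[
z(s)=r(\sinh s,\cosh s,0,\dots,0).
\]
It therefore suffices to prove that
\begin{equation}\label{e:goal}
\int h(s)\big(C_+(z(s))-C_-(z(s))\big)ds=O(\eps^\infty),
\end{equation}
uniformly for $r$ in a compact subset of $(0,\infty)$ and $h$ in a bounded subset of $C_c^\infty(\R)$.

Write $\zeta=s+i\vt$, let $G'$ be the translate of $G$ by $r$ in the direction $\xi_1$, and set
\[
D(\zeta)=\Pi_b\,U(\Lambda_s)\,[R_\vt(FG')]\,U(\Lambda_s)^*\,\Pi_b .
\]
This function is entire by Lemma \ref{l:CR}. We will show that both terms of \eqref{e:goal} equal $\int h(s)D(s)ds+O(\eps^\infty)$.

Let $\vt_0=\eps^b$, and let $N$ be such that $\|F\|_\infty\|G\|_\infty=O(\eps^{-N})$. By rotation invariance of $F$ and $G$,
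\[
R_\vt(FG')=F\,G_\xi,\qquad \xi=r(\sin\vt,\cos\vt,0,\dots,0).
\]
For $|\vt|\le\vt_0$ this variable is localised in a slab of width $C\eps^b$. The range of $U(\Lambda_s)^*\Pi_b$ has energy at most $C\eps^{-b}$. Hence $\|D(\zeta)\|\le C\eps^{-N}$ by \eqref{e:form}.

We have $\operatorname{Im}z(\zeta)=r\sin\vt\,(\cosh s,\sinh s,0,\dots,0)$. For $0\le\vt\le\vt_0$, the spectrum condition therefore gives
\[
|U(z(\zeta))|\le e^{-c\vt H},\qquad \|U(-z(\zeta))\Pi_b\|\le C .
\]
It follows that $\|C_+(z(\zeta))\|\le C\eps^{-N}$ in this range.

Now take $\vt=\vt_0$, which is much larger than $\eps$. We claim that, with $z=z(\zeta)$,
\begin{equation}\label{e:D}
D(\zeta)=\big(\Pi_b[F]e^{-\eps H}\big)\big(e^{2\eps H}U(z)\big)\big(e^{-\eps H}[G]U(-z)\Pi_b\big).
\end{equation}
Indeed, apply \eqref{e:rules} to $[FG_\xi]$ and insert $\un(H\le E)$ in the middle. All vectors then have bounded energy, so we may use the Lorentz invariance of $[F]$ and $[G]$ to carry out the conjugation by $U(\Lambda_s)$. This replaces $z(i\vt)$ by $z(\zeta)$, and the cutoff by a boosted cutoff. Letting $E\to\infty$ gives \eqref{e:D}, because its three factors are bounded.

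Inserting $\Pi$ in the middle factor of \eqref{e:D} gives $C_+(z)$. Hence
\begin{equation}\label{e:high}
\|D(\zeta)-C_+(z(\zeta))\|\le C\eps^{-N}e^{-(c\eps^b-2\eps)/\eps}=O(\eps^\infty),\qquad \vt=\vt_0 .
\end{equation}

Let $\tilde h(\zeta)=\sum_{j\le n}h^{(j)}(s)(i\vt)^j/j!$, so that $\bar\partial\tilde h=O(|\vt|^n)$. If $\Psi$ is holomorphic and $O(\eps^{-N})$ for $0\le\vt\le\vt_0$ and $s\in\supp h$, Stokes' formula gives
\[
\int h(s)\Psi(s)\,ds=\int(\tilde h\Psi)(s+i\vt_0)\,ds+O(\eps^{b(n+1)-N}).
\]
We apply this to $\Psi=D-C_+\circ z$. By \eqref{e:high}, and since $n$ is arbitrary, we obtain the assertion for $C_+$.

For $\vt=-\vt_0$, the factor $G_\xi$ lies at earlier Euclidean times than $F$, so \eqref{e:rules} gives the opposite order. The same argument on $-\vt_0\le\vt\le0$ proves the assertion for $C_-$.
\end{proof}

\subsection{Local subalgebras and resolvents}

Let $\cS(\cO)$ be the set of all $A_F(f)$, with $F$ a scalar family and $(f_\eps)$ bounded in $C_c^\infty(\cO)$. We take its commutant and bicommutant modulo $\fN$:
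\begin{align*}
\fC(\cO)&:=\{Y\in\fM:\ [Y,A]\in\fN\text{ for all }A\in\cS(\cO)\},\\
\fM(\cO)&:=\{X\in\fM:\ [X,Y]\in\fN\text{ for all }Y\in\fC(\cO)\}.
\end{align*}
The $\fM(\cO)$ are unital $*$-algebras, increasing in $\cO$, and $\cS(\cO)\subset\fM(\cO)$. By \eqref{e:cov}, $\alpha_\gamma\fM(\cO)=\fM(\gamma\cO)$.

\begin{lemma}\label{l:alg}
\begin{enumerate}
\item If $\cO_1$ and $\cO_2$ are spacelike separated, then $[\fM(\cO_1),\fM(\cO_2)]\subset\fN$.
\item Let $\Gamma$ be a compact subset of the Poincar\'e group with $\Gamma\,\overline{\cO_1}\subset\cO$, and let $\nu$ be a finite measure on $\Gamma$. If $X\in\fM(\cO_1)$, then $\int\alpha_\gamma X\,\nu(d\gamma)\in\fM(\cO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition \ref{p:loc} says that $\cS(\cO_1)\subset\fC(\cO_2)$. Hence $\fM(\cO_2)\subset\fC(\cO_1)$, which is item 1.

For any choice of points $\gamma_\eps\in\Gamma$, \eqref{e:cov} shows that $\alpha_{\gamma_\eps}$ maps $\cS(\cO_1)$ into $\cS(\cO)+\fN$. Its inverse therefore maps $\fC(\cO)$ into $\fC(\cO_1)$, and so $(\alpha_{\gamma_\eps}X_\eps)\in\fM(\cO)$. Each of the estimates expressing this membership holds uniformly over $\gamma\in\Gamma$, since we may choose $\gamma_\eps$ to nearly maximise the norm in question. These estimates can thus be integrated against $\nu$.
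\end{proof}

Let $w$ be a multiple of $\exp(-1/(1-|x|^2/r^2))\un_{|x|<r}$ with $\int w=1$, where $|x|$ is the Euclidean norm. For all $j\ge1$ and $\eta\in(0,1)$ it satisfies
\begin{equation}\label{e:w}
|\partial_0^jw|\le C_{j,\eta}\,w^{1-\eta}.
\end{equation}

\begin{proposition}\label{p:res}
Let $A=A_F(f)$ with $f\in C_c^\infty(\cO_1)$ real, and assume that $\supp w+\overline{\cO_1}\subset\cO_2$. For a fixed $\lambda\ge1$, set
\[
Q=\int w(x)\,\alpha_x(A)^2\,dx,\qquad J=(1+Q/\lambda)^{-1}.
\]
Then $J\in\fM(\cO_2)$.
\end{proposition}

\begin{proof}
Let $\|A\|=O(\eps^{-N})$ with $N\ge1$. For $\sigma\in(0,1]$ we have $w^{1-\eta}\le\sigma^{-\eta}(w+\sigma)$. We take $\sigma=\eps^{2N}$. Since $\alpha_x(A)^2\ge0$, \eqref{e:w} gives
\[
\pm\,\partial^jQ=\pm(-1)^j\int\partial_0^jw(x)\,\alpha_x(A)^2\,dx\le C\eps^{-2N\eta}(Q+1).
\]
Therefore $\|J^{1/2}(\partial^jQ)J^{1/2}\|\le C\eps^{-2N\eta}$.

Now $\partial^kJ$ is a linear combination of products $J(\partial^{j_1}Q)J\cdots(\partial^{j_n}Q)J$ with $n\le k$. Choosing $\eta=1/(2Nk)$, we get $\|\partial^kJ\|\le C_k\eps^{-1}$. Thus $J\in\fM$ by Lemma \ref{l:crit}.

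By Lemma \ref{l:alg}, $Q\in\fM(\cO_2)$. For $Y\in\fC(\cO_2)$ we conclude that $[J,Y]=-\lambda^{-1}J[Q,Y]J\in\fN$.
\end{proof}

\section{The real-time field}

By (E3), the closed graph theorem and translation invariance, there is an integer $\ell$ such that
\begin{equation}\label{e:order}
\|\phi(u)\|_q\le C\|u\|_{C^\ell}
\end{equation}
for all $u$ supported in a given bounded set. Only $C$ depends on that set. We extend $\phi$ to $C_c^\ell$ by continuity.

Let $\rho_\eps$ be a smooth radial approximate identity supported in $B(0,\eps)$. From now on $F$ denotes the scalar family
\[
F_\eps:=\phi(\rho_\eps)\,\un\big(|\phi(\rho_\eps)|\le\eps^{-M}\big),
\]
and we write $A(f)=A_F(f)$. Since $\|\phi(\rho_\eps)\|_q\le C\eps^{-d-\ell}$, we can fix $M$ so large that
\begin{equation}\label{e:trunc}
\|F_\eps-\phi(\rho_\eps)\|_{q'}\le\eps^{M(q/q'-1)}\|\phi(\rho_\eps)\|_q^{q/q'}\longrightarrow0 .
\end{equation}

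We need one step of the analytic continuation of \cite{Gla74,OS75}. A single step requires no growth condition.

\begin{lemma}\label{l:cross}
Let $Y\in L^{q'}$ be localised in $\{0<\xi_0<a\}$ and $G\in L^p$ in $\{\xi_0>T\}$, with $T\ge a$. The function $z\mapsto\os{Y\,\tau_zG}$, defined for $z>a-T$, has a holomorphic extension $V(Y,G;z)$ to the sector $|\arg(z+T-a)|<\pi/4$. Locally uniformly in this sector,
\[
\|V(Y,G;z)\|\le C\|Y\|_{q'}\|G\|_p .
\]
If $Y$ is bounded, then $\langle\psi,V(Y,G;z)\rangle=\langle\psi,[Y]e^{-zH}\hat G\rangle$ for all $\psi\in\cH_b$.
\end{lemma}

\begin{proof}
After translating $G$ we may assume that $T=a$. We normalise $\|Y\|_{q'}=\|G\|_p=1$.

For $t_1>0$, the variable $Z=\overline{\theta(Y\tau_{t_1}G)}\,Y$ is localised in $\{\xi_0<a\}$, and $\|Z\|_2\le1$ by H\"older's inequality. Hence
\[
\big\langle\os{Y\tau_{t_1}G},\os{Y\tau_{t_2}G}\big\rangle=\big\langle\os{\overline{\theta\tau_{-a}Z}},\,e^{-t_2H}\os{\tau_{-a}G}\big\rangle
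\]
extends holomorphically to $\operatorname{Re}t_2>0$, with modulus at most $1$.

Let $v(u)=e^{-u^2}\os{Y\tau_{e^u}G}$ for $u\in\R$, and let $\tilde v$ be its Fourier transform. In
\[
\|\tilde v(k)\|^2=\iint e^{ik(u_1-u_2)}\langle v(u_1),v(u_2)\rangle\,du_1du_2
\]
we shift $u_2$ by $-i\,\mathrm{sgn}(k)\pi/2$. This gives $\|\tilde v(k)\|\le Ce^{-\pi|k|/4}$. Thus $v$ extends to $|\operatorname{Im}u|<\pi/4$ with the stated bound.

The last assertion holds for real $z$ by the definition of $[Y]$, and both sides are holomorphic.
\end{proof}

\begin{proposition}\label{p:field}
Let $T\ge T_0+3$, with $T_0>0$, and let $G\in L^p$ be localised in $\{\xi_0>T\}$.
\begin{enumerate}
\item There is an $\cH$-valued distribution $\cW(t+i\tau,\vx)$ in $\vx$, holomorphic for $|t|<T_0$ and $0<\tau<1$, such that $\cW(i\tau,\vx)=\os{\phi(\tau,\vx)G}$.
\item For $f\in C_c^\infty(\{|x_0|<T_0\})$, the following limit exists:
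\[
\Phi(f)\hat G:=\lim_{\tau\downarrow0}\int f(t,\vx)\,\cW(t+i\tau,\vx)\,dt\,d\vx .
\]
\item As $\eps\to0$, $A(f)\hat G\to\Phi(f)\hat G$ in norm. For $f$ supported in a given compact set,
\[
\sup_\eps\|A(f)\hat G\|\le C\|f\|_{C^{2\ell+2}}\|G\|_p .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k(\tau,t,\vx)$ be a function in $C_c^\ell(\R^{d+1})$ supported in $\{0\le\tau\le1,\ |t|<T_0\}$, and write $k_t=k(\cdot,t,\cdot)$. Using Lemma \ref{l:cross} with $a=2$, we set
\begin{align*}
\cW(k)&:=\int e^{itH}\,V(\phi(k_t),G;it)\,dt,\\
\cW_\eps(k)&:=\int k(\tau,t,\vx)\,\Pi F(t+i\tau,\vx)\Pi\,\hat G\ d\tau\,dt\,d\vx .
\end{align*}
By \eqref{e:order}, $\|\cW(k)\|\le C\|k\|_{C^\ell}\|G\|_p$. We first show that $\cW_\eps(k)$ satisfies the same bound and converges to $\cW(k)$.

By \eqref{e:form}, removing the right-hand projection $\Pi$ from $\cW_\eps(k)$ causes an error of at most
\[
C\eps^{-M}\|k\|_\infty\|e^{2H}(1-\Pi)\hat G\|\le C\eps^{-M}e^{-(T-2)/\eps}\|k\|_\infty\|G\|_p .
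\]
Let $Y_t=\tau_\eps\int k_t(\xi)F_\xi\,d\xi$. This variable is bounded and localised in $\{0<\xi_0<2\}$. By \eqref{e:rules} and Lemma \ref{l:cross}, the remaining expression equals
\[
\Pi e^{\eps H}\int e^{itH}\,V(Y_t,G;\eps+it)\,dt .
\]
By \eqref{e:order} and \eqref{e:trunc}, we have $\|Y_t\|_{q'}\le C\|k\|_{C^\ell}$, and $Y_t\to\phi(k_t)$ in $L^{q'}$. The operators $\Pi e^{\eps H}$ are bounded by $e$ and converge strongly to $1$. The bound and the convergence follow.

The form $F(t+i\tau,\vx)$ is holomorphic in $t+i\tau$. Thus $\cW_\eps$, and hence $\cW$, vanishes on $(\partial_\tau-i\partial_t)k$ for all smooth $k$ supported in $0<\tau<1$. So $\cW$ is holomorphic in this region. The vector $e^{itH}V(\phi(u),G;it)$ is continuous in $t$ and equals $\os{\phi(u)G}$ at $t=0$. This proves item 1.

For the boundary value we use an almost analytic extension, as in \cite[Sec.~3.1]{Hor90}. Let $\beta$ be smooth, equal to $1$ near $0$ and supported in $[-1/2,1/2]$. Set
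\[
f^\sharp:=-\un_{\tau\ge0}\,(\partial_\tau-i\partial_t)\Big(\beta(\tau)\sum_{j\le\ell+1}\frac{(i\tau)^j}{j!}\,\partial_t^jf\Big).
\]
Then $f^\sharp\in C_c^\ell$ and $\|f^\sharp\|_{C^\ell}\le C\|f\|_{C^{2\ell+2}}$. By Stokes' formula, $A(f)\hat G=\cW_\eps(f^\sharp)$. For the same reason, the integral in item 2 at a small height $\tau$ equals $\cW$ applied to the translate of $f^\sharp$ by $\tau$. Items 2 and 3 follow, with $\Phi(f)\hat G=\cW(f^\sharp)$.
\end{proof}

By item 3, $\Phi(f)$ is a well-defined linear operator on $\cD_T$. It is symmetric for real $f$, and $\Phi(f)\hat G$ is continuous in $f$ and in $G\in L^p$.

\section{Construction of the net}

\subsection{The limit space}

To keep the Poincar\'e action continuous in the limit, we borrow the uniform continuity condition of the scaling algebras of Buchholz and Verch \cite{BV95}. Let $\fB(\cO)$ be the $*$-algebra of all $X\in\fM(\cO)$ such that
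\[
\sup_\eps\|X_\eps\|<\infty,\qquad \lim_{\gamma\to1}\ \sup_\eps\|\alpha_\gamma X_\eps-X_\eps\|=0 .
\]
These algebras are increasing in $\cO$ and covariant.

Fix a free ultrafilter on the set of values of $\eps$. In the corresponding ultrapower of $\cH$, let $\cH^*$ be the closure of the set of classes of bounded sequences $(\psi_\eps)$ such that
\[
\lim_{\gamma\to1}\ \sup_\eps\|U(\gamma)\psi_\eps-\psi_\eps\|=0 .
\]
This space contains $\cH$, as the constant sequences. It is invariant under the termwise actions of $U$ and of $\fB(\cO)$, and $U$ is strongly continuous on it. For such sequences, integrals $\int k(x)U(x)\psi_\eps\,dx$ with $k\in L^1$ are approximated by finite sums uniformly in $\eps$. Hence the spectrum condition holds on $\cH^*$.

\begin{lemma}\label{l:exact}
If $\cO_1$ and $\cO_2$ are spacelike separated, then $\fB(\cO_1)$ and $\fB(\cO_2)$ commute on $\cH^*$.
\end{lemma}

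\begin{proof}
Let $(\psi_\eps)$ be as above. Writing $e^{-\delta H}$ as the Poisson average of $e^{itH}$, we see that $\sup_\eps\|(1-e^{-\delta H})\psi_\eps\|\to0$ as $\delta\to0$. It follows that $(1-\Pi_{1/2})\psi_\eps\to0$.

By Lemma \ref{l:alg}, a commutator $Z$ of the two algebras belongs to $\fN$. It is also uniformly bounded. Therefore $Z\psi_\eps=Z\Pi_{1/2}\psi_\eps+o(1)\to0$.
\end{proof}

\subsection{Bounded approximations of the field}

\begin{proposition}\label{p:approx}
Let $f\in C_c^\infty(\cO)$ be real, let $\chi_1,\dots,\chi_n\in\cD_{T(\cO)}$ and let $\eta>0$. There is a self-adjoint $X\in\fB(\cO)$ such that $\|X\chi_j-\Phi(f)\chi_j\|_{\cH^*}\le\eta$ for all $j$.
\end{proposition}

\begin{proof}
Choose double cones such that $\supp f\subset\cO_1$, $\overline{\cO_1}\subset\cO_2$ and $\overline{\cO_2}\subset\cO$. Take the support of $w$ so small that Proposition \ref{p:res} applies, and that $\|\Phi(w*f-f)\chi_j\|\le\eta/3$ for all $j$. Write $f_x=f(\cdot-x)$ and $B=A(w*f)$, and define
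\[
L:\cH\to L^2(w\,dx;\cH),\qquad (L\psi)(x)=A(f_x)\psi .
\]
The operator $Q$ of Proposition \ref{p:res} is $L^*L$. By Jensen's inequality, $\|B\psi\|\le\|L\psi\|$.

Let $X^\lambda=JBJ$. This is a self-adjoint element of $\fM(\cO_2)$, and $\|X^\lambda\|\le\|LJ\|\le\sqrt\lambda$. With $J'=(1+LL^*/\lambda)^{-1}$ we have $LJ=J'L$. Hence, for $\chi=\chi_j$,
\begin{equation}\label{e:two}
\|X^\lambda\chi-B\chi\|\le\|(1-J)B\chi\|+\|(1-J')L\chi\| .
\end{equation}

We claim that the right side tends to $0$ when first $\eps\to0$ and then $\lambda\to\infty$. By Proposition \ref{p:field} and dominated convergence, $B\chi$ and $L\chi$ converge in norm as $\eps\to0$. Since $1-J$ and $1-J'$ are contractions, it suffices to check the corresponding claim on total sets of fixed vectors. For $\psi\in\cD_{T(\cO)}$ and $h\in L^\infty$,
\begin{align*}
\|(1-J)\psi\|^2&\le\lambda^{-1}\|L\psi\|^2,\\
\|(1-J')(h\otimes\psi)\|^2&\le\lambda^{-1}\|L^*(h\otimes\psi)\|^2\le\lambda^{-1}\|h\|_\infty^2\|L\psi\|^2 .
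\end{align*}
The norm $\|L\psi\|$ is bounded uniformly in $\eps$ by Proposition \ref{p:field}. This proves the claim.

By \eqref{e:two} we can thus fix $\lambda$ such that
\[
\limsup_{\eps\to0}\|X^\lambda\chi_j-\Phi(f)\chi_j\|\le2\eta/3\qquad\text{for all }j.
\]
Finally let $X=\int\alpha_\gamma(X^\lambda)\,\nu(d\gamma)$, where $\nu$ is a probability measure with a continuous density, supported in a small neighbourhood of the identity. Then $X\in\fM(\cO)$ by Lemma \ref{l:alg}. Left translations are continuous in $L^1$ of Haar measure, so $X\in\fB(\cO)$. For $\chi=\chi_j$ and $\chi'=\Phi(f)\chi$,
\[
\|\alpha_\gamma(X^\lambda)\chi-\chi'\|\le\sqrt\lambda\,\|U(\gamma)^*\chi-\chi\|+\|X^\lambda\chi-\chi'\|+\|U(\gamma)\chi'-\chi'\| .
\]
The first and last terms add up to at most $\eta/3$ if the support of $\nu$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:net}]
\emph{The net.} For each integer $T$, let $\cD_T^0\subset\cD_T$ be the image of a countable $L^p$-dense set of variables localised in $\{\xi_0>T\}$. For each double cone $\cO_1$ with rational tips, fix a countable dense set of real test functions in $\cO_1$. Apply Proposition \ref{p:approx} to every such cone and test function, every component, every finite subset of $\cD_T^0$ with $T\ge T(\cO_1)$, and every $\eta=1/n$. This selects countably many elements $X\in\fB(\cO_1)$.

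Let $\fB_0(\cO)\subset\fB(\cO)$ be the unital algebra generated by the $\alpha_\gamma X$, where $X$ was selected for $\cO_1$ and $\gamma\cO_1\subset\cO$. Let $\cK\subset\cH^*$ be the closed span of $\bigcup_\cO\fB_0(\cO)\cH$, and let $\fA(\cO)$ be the von Neumann algebra generated by $\fB_0(\cO)$ on $\cK$. The space $\cK$ is invariant under $U$. It is separable because $\cH$ is separable and $\gamma\mapsto\alpha_\gamma X$ is norm continuous. Isotony and covariance hold by construction, and locality is Lemma \ref{l:exact}.

\emph{Affiliation.} Let $f\in C_c^\infty(\cO)$ be real and let $T=T(\cO)$. There is a double cone $\cO_1$ with rational tips such that $\supp f\subset\cO_1\subset\cO$. Using the continuity of $\Phi$ in $f$, we find self-adjoint $X_n\in\fA(\cO)$ such that $X_n\chi\to\Phi(f)\chi$ for all $\chi\in\cD_T^0$. For finitely many $Y_j\in\fA(\cO)'$ and $\chi_j\in\cD_T^0$,
\[
X_n\sum_jY_j\chi_j\longrightarrow\sum_jY_j\Phi(f)\chi_j .
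\]
The limit therefore defines a symmetric operator on the span $\mathcal E$ of $\fA(\cO)'\cD_T^0$, with values in $\overline{\mathcal E}$. We extend it by $0$ on $\mathcal E^\perp$. Both subspaces are invariant under $\fA(\cO)'$, and the operator commutes with $\fA(\cO)'$. Its closure $\tilde\Phi(f)$ is thus a closed symmetric operator affiliated with $\fA(\cO)$. It extends $\Phi(f)$ on all of $\cD_T$, by continuity in $G\in L^p$.

\emph{The vacuum sector.} Assume that all moments are finite. The projection onto $\cK_0$ commutes with $U$ and with every $\fA(\cO)$, hence with every $\tilde\Phi(f)$. We argue by induction on the number of factors in the vectors that span $\cH_0$.

Let $G$ be an ordered product localised in $\{\xi_0>a\}$, or the constant $1$, and assume that $\hat G\in\cK_0$. For large $z$, the vector $e^{-zH}\hat G$ lies in $\cK_0\cap\cD_T$. The associated function $\cW$ of Proposition \ref{p:field} then has its boundary values in $\cK_0$. A holomorphic function whose boundary value vanishes on an interval is zero, so $\cW$ takes its values in $\cK_0$. Thus $\os{\phi(u)\tau_zG}\in\cK_0$ for large $z$ and for $u$ supported in $\{0<\xi_0<1\}$.

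By a partition of unity and the invariance of $\cK_0$ under $e^{-tH}$, the same holds for $u$ supported in $\{0<\xi_0<a\}$. By Lemma \ref{l:cross} this vector is analytic in $z>0$, and it is continuous at $z=0$. Hence $\os{\phi(u)G}\in\cK_0$, which completes the induction.
\end{proof}

\section{Application to Wightman fields}

\begin{proof}[Proof of Theorem \ref{t:W}]
Denote the Wightman fields by $\varphi$, and omit the component indices. The vector-valued distribution $\varphi(x_1)\cdots\varphi(x_n)\Omega$ is the boundary value of a function holomorphic in a tube. This tube contains the Euclidean points with $0<\xi_{1,0}<\dots<\xi_{n,0}$.

Smearing at these points gives vectors of the Wightman domain, whose scalar products are Schwinger functions and whose span is dense \cite{OS73}. By assumption, they have the same scalar products as the vectors $\os{\phi(u_1)\cdots\phi(u_n)}$. This identifies the Wightman space with $\cH_0$.

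The identification intertwines translations and spatial rotations. The two boost groups have the same continuation to small imaginary rapidities on these vectors, namely the rotation of the Euclidean points. Their orbits are therefore analytic and agree for small rapidities, so the two groups coincide.

Let $f\in C_c^\infty(\cO)$ be real, and let $\mathcal E$ be the span of $\Omega$ and of the ordered vectors with all times larger than $T(\cO)$. For $\chi\in\mathcal E$, the vectors $\varphi(f)\chi$ and $\Phi(f)\chi$ are boundary values of holomorphic functions that agree at Euclidean times. Hence $\varphi(f)=\Phi(f)$ on $\mathcal E$.

We check that $\mathcal E$ is a core for $\varphi(f)$. Let $(\psi_1,\psi_2)$ be orthogonal to the graph of the restriction to $\mathcal E$. For each $n$, the tempered distribution
\[
\langle\psi_1,\varphi(x_1)\cdots\varphi(x_n)\Omega\rangle+\langle\psi_2,\varphi(f)\varphi(x_1)\cdots\varphi(x_n)\Omega\rangle
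\]
is the boundary value of a function holomorphic in the same tube. This function vanishes on an open set of Euclidean points, hence identically. So $(\psi_1,\psi_2)$ is orthogonal to the whole graph of $\varphi(f)$.

It follows that $\tilde\Phi(f)$ extends $\varphi(f)$. It remains to restrict the net of Theorem \ref{t:net} and the operators $\tilde\Phi(f)$ to $\cK_0\supset\cH_0$, where $\Omega$ is cyclic.
\end{proof}

\begin{remark}
Let $f_1,\dots,f_n$ be real and supported in mutually spacelike double cones $\cO_1,\dots,\cO_n$. Then the $\varphi(f_j)$ have strongly commuting self-adjoint extensions in a larger Hilbert space.

Indeed, the Cayley transform $V_j$ of $\tilde\Phi(f_j)$ is a partial isometry in $\fA(\cO_j)$. The unitary
\[
\begin{pmatrix}V_j&1-V_jV_j^*\\1-V_j^*V_j&V_j^*\end{pmatrix}
\]
is the Cayley transform of a self-adjoint extension of $\tilde\Phi(f_j)\oplus(-\tilde\Phi(f_j))$. Using a separate factor $\mathbf C^2$ for each $j$, these unitaries commute.

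In particular, $\langle\Omega,P(\varphi(f_1),\dots,\varphi(f_n))\Omega\rangle\ge0$ for every polynomial $P$ that is non-negative on $\R^n$, whether or not it is a sum of squares.
\end{remark}

\end{document}
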